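\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\pg}{\widetilde{p}_g}

\begin{document}

\title[Inequalities for Spectra and Spectral Genera]{Inequalities for Spectra and Spectral Genera of Hypersurface Singularities}
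\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The spectrum of an isolated hypersurface singularity in $n$ variables consists of $\mu$ rational numbers, placed symmetrically in $(0,n)$. We regard it as a probability distribution and prove that it is dominated, in the convex order, by the sum of $n$ independent uniform variables. In this sense K.~Saito's limit distribution bounds every spectrum, as he expected. We deduce optimal bounds for all central moments and a criterion for convergence to the limit distribution.

A refinement of the argument settles the conjecture of Eriksson and Freixas i Montplet on the spectral genus: every isolated hypersurface singularity in $n\ge2$ variables satisfies $\pg\le(\mu-1)/(n+1)!$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The spectrum of a singularity comes from Steenbrink's mixed Hodge structure on the cohomology of the Milnor fiber \cite{Ste}. Throughout, $f\colon(\mathbb{C}^n,0)\to(\mathbb{C},0)$ is a holomorphic germ in $n\ge2$ variables with an \emph{isolated} critical point, and $\mu$ is its Milnor number. Its \emph{spectral numbers} are rational numbers
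\[
0<\alpha_1\le\cdots\le\alpha_\mu<n,\qquad \alpha_i+\alpha_{\mu+1-i}=n,
\]
such that the $e^{2\pi\sqrt{-1}\alpha_i}$ are the eigenvalues of the monodromy.

K.~Saito \cite{KSai} compared the distribution of these numbers with that of the sum $\U_n$ of $n$ independent variables uniform on $[0,1]$. He obtained $\U_n$ as a limit for quasi-homogeneous singularities with weights tending to zero, and Almir\'on and Schulze \cite{AS} did so for dilated Newton diagrams. Saito also expected the limit to be a bound for each individual spectrum (see \cite[(2.5)]{KSai} and \cite[Section 1]{BH}). Several conjectures point in this direction. Those of Durfee and Saito concern the number of $\alpha_i\le1$. Hertling \cite{Her} proposed $(\alpha_\mu-\alpha_1)/12$ as a bound for the variance, and Br\'elivet and Hertling \cite{BH} predicted signs for certain combinations of higher moments. Hertling's bound holds for $n=2$ \cite{Bre}, but it was recently disproved for $n=4$ \cite{BKL}.

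Eriksson and Freixas i Montplet \cite{EF} introduced the \emph{spectral genus}
\[
\pg\;:=\;\sum_{\alpha_i<1}(1-\alpha_i),
\]
which enters the asymptotics of analytic torsion in a degeneration. They conjectured that
\begin{equation}\label{eq:EF}
\pg\;\le\;\frac{\mu-1}{(n+1)!}.
\end{equation}
(Their germs have $n+1$ variables.) They proved \eqref{eq:EF} for homogeneous singularities, for non-degenerate singularities with large Newton polyhedra, and for quasi-homogeneous or irreducible curves. They also showed that Durfee's conjecture implies the weaker bound with $\mu$ in place of $\mu-1$.

These problems have a parallel in the work of Cheng and Lin \cite{CL}. They normalize the Chow polynomial of a matroid to a probability distribution and bound all its central moments by comparison with a family of variables that is closed under independent sums. The family that they extract from Boolean matroids has centered moment generating function $\big(\sinh(z/2)/(z/2)\big)^{d+2}$ \cite[Section 3.1]{CL}. For $d+2=n$ this is the function of $\U_n-n/2$. We define a random variable $\X_f$ by
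\[
\Pr(\X_f=\alpha)\;=\;\frac{\#\{i:\alpha_i=\alpha\}}{\mu},
\]
and ask, in analogy with \cite{CL}, whether all its central moments are bounded by those of $\U_n$. Our first result shows that the comparison holds for every convex function. It gives one precise form to Saito's expectation.

\begin{mainthm}[Theorem~\ref{thm:convex}]\label{thm:A}
For every $f$ and every convex function $\varphi\colon\mathbb{R}\to\mathbb{R}$,
\[
\E\big[\varphi(\X_f)\big]\;\le\;\E\big[\varphi(\U_n)\big].
\]
For each $\varphi$, the right-hand side is the supremum of the left-hand side over all $f$.
\end{mainthm}

In particular, spectra satisfy the analogue of the normal bound of \cite[Section 3.3]{CL}.

\begin{maincor}[Corollary~\ref{cor:moments}]
For every integer $k\ge1$,
\[
\E\Big[\big(\X_f-\tfrac n2\big)^{2k}\Big]\;\le\;\E\Big[\big(\U_n-\tfrac n2\big)^{2k}\Big]\;\le\;\Big(\frac n{12}\Big)^k(2k-1)!!.
\]
\end{maincor}

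It also follows that a sequence of spectra converges to Saito's distribution exactly when the variances converge to $n/12$ (Corollary~\ref{cor:limit}).

Write $u_+=\max(u,0)$. For $\varphi(u)=(1-u)_+$, Theorem~\ref{thm:A} reads $\pg\le\mu/(n+1)!$. Our second result sharpens this to the conjectured inequality.

\begin{mainthm}[Theorem~\ref{thm:genus}]\label{thm:B}
The inequality \eqref{eq:EF} holds for every isolated hypersurface singularity in $n\ge2$ variables.
\end{mainthm}

We find the independent summands in characteristic $p$. If $J$ is the Jacobian ideal, the quotient by its Frobenius power $J^{[p]}$ consists of $\mu$ copies of a tensor product of $n$ truncated polynomial rings. Its normalized $J$-adic Hilbert function is thus the distribution of a sum of $n$ independent variables uniform on $\{0,\dots,p-1\}$. We compare this distribution with the spectrum by estimating one twisted de Rham cokernel in two ways.

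Several tools are borrowed. The lengths of quotients by $J^k+J^{[p]}$ are standard in Hilbert--Kunz theory \cite{WY}, which Ma and Zuo \cite{MZ} applied to the ratio of the Milnor and Tjurina numbers. The filtration in Section~\ref{sec:dec} is a form of Deligne's d\'ecalage, used as in the Berthelot--Ogus proof of Mazur's theorem \cite[Section 8]{BO}. The passage to initial ideals in Section~\ref{sec:genus} follows de~Fernex, Ein and Musta\c{t}\u{a} \cite{dFEM}.

\subsection*{Organization}
Section~\ref{sec:pre} expresses the spectrum on a resolution and reduces this description modulo $p$.

In Section~\ref{sec:moment} we prove Theorem~\ref{thm:A} and its corollaries.

In Section~\ref{sec:genus} we bound the spectral genus by an integral over a union of lattice cubes and prove Theorem~\ref{thm:B}. An elementary estimate is deferred to Appendix~\ref{sec:app}.

\section{Preliminaries}\label{sec:pre}

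By finite determinacy we may take $f$ to be a polynomial. Let $X\subseteq\mathbb{A}^n$ be an affine neighborhood of $0$ containing no other critical point. We write $f_i=\partial_if$, $J=(f_1,\dots,f_n)$, $dx=dx_1\wedge\dots\wedge dx_n$, and
\[
\sigma(\alpha)\;:=\;\#\{i:\alpha_i\le\alpha\}.
\]

\subsection{The microlocal filtration}
Let $B_f=\bigoplus_{k\ge0}\OO_X\partial_t^k$ be the direct image of $\OO_X$ under the graph of $f$. It carries the filtration $F$ by the order in $\partial_t$ and the Kashiwara--Malgrange filtration $V$, indexed so that $\partial_tt-\beta$ is nilpotent on $\gr_V^\beta$. For $\alpha=k+\beta$ with $k\in\mathbb{Z}_{\ge0}$ and $0\le\beta<1$, define an ideal $I_\alpha$ by
\[
\gr^F_kV^{>\beta}B_f\;=\;I_\alpha\,\partial_t^k.
\]
This is the term $\widetilde V^{>\alpha}\OO_X$ of M.~Saito's microlocal filtration. The vanishing cycles of $f$ form a Hodge module supported at the origin, and their Hodge filtration gives the following description of the spectrum.

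\begin{theorem}[\cite{SS,MSai94}; see {\cite[Section 1]{JKSY}}]\label{thm:micro}
The ideals $I_\alpha$ form a discrete decreasing filtration, trivial away from $0$, with $I_0=\OO_X$ and $JI_\alpha\subseteq I_{\alpha+1}$. Let $\xi_i$ act on $\bigoplus_{\alpha>0}I_{\alpha-\varepsilon}/I_\alpha$, where $0<\varepsilon\ll1$, as the operator of degree $1$ induced by $f_i$. This graded module is free over $\mathbb{C}[\xi_1,\dots,\xi_n]$, with a basis in degrees $\alpha_1,\dots,\alpha_\mu$.
\end{theorem}

\subsection{Logarithmic forms on a resolution}
Let $\pi\colon Y\to X$ be a projective log resolution of $f$ that is an isomorphism over $X\setminus\{0\}$. We also write $f$ for $f\circ\pi$. Let $D$ be its divisor and $E=D_{\mathrm{red}}$. Set
\[
\Omega^i_\beta\;:=\;\Omega^i_Y(\log E)\big(-E-\lfloor\beta D\rfloor\big)\;\subseteq\;\Omega_Y^i\quad(\beta\ge0),\qquad \Omega^i_\beta:=0\quad(\beta<0).
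\]
For $\alpha\ge0$, let $C_\alpha$ be the complex with terms $C_\alpha^i=\Omega^i_{\alpha-n+i}$ and differential $df\wedge$. The next proposition follows from Saito's direct image theorem; compare \cite{CM}.

\begin{proposition}\label{prop:resolution}
For $0\le\alpha<1$ we have $\HH^n(Y,C_\alpha)=H^0(Y,\Omega^n_\alpha)=I_\alpha\,dx$, and $I_\alpha$ has colength $\sigma(\alpha)$. For $\alpha\ge1$ we have $\dim\HH^n(Y,C_\alpha)=\mu-\sigma(\alpha)$.
\end{proposition}

\begin{proof}
For $\alpha<1$, the only term of $C_\alpha$ is $\Omega^n_\alpha=\omega_Y(-\lfloor\alpha D\rfloor)$. Its sections form the multiplier ideal of $f^\alpha$, which is $I_\alpha$ by \cite{BS}. Theorem~\ref{thm:micro} gives the colength.

The logarithmic form $df/f$ vanishes nowhere on $Y$. Hence $C_\alpha$ is exact for $\alpha\ge n$, and we may assume $\alpha=k+\beta$ with $1\le k<n$ and $0\le\beta<1$. Let $\Theta\subseteq T_Y(-\log E)$ be the kernel of $df/f$. The only cohomology sheaf of $C_\alpha$ is
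\begin{equation}\label{eq:sheaf}
\omega_Y(-\lfloor\beta D\rfloor)\otimes\textstyle\bigwedge^k\Theta,\qquad\text{in degree }n-k.
\end{equation}
The description of $V$ in the normal crossing case \cite[Section 3]{MSai90} gives
\[
\gr^FV^{>\beta}B_{f\circ\pi}\;\cong\;\OO_Y(-\lfloor\beta D\rfloor)\otimes\Sym T_Y/(\Theta),
\]
and a local basis of $\Theta$ is a regular sequence in $\Sym T_Y$. The graded de Rham complex is obtained by applying $\omega_Y\otimes^{L}_{\Sym T_Y}(-)$ and shifting by $n$. By the Koszul resolution, its $k$-th piece is again \eqref{eq:sheaf}.

Projective direct images are strict for $F$ and $V$ \cite[3.3.17 and 5.3.1]{MSai88}. The summands of $\pi_+B_{f\circ\pi}$ other than $B_f$ are supported on $t=0$, so their $V^{>0}$ vanishes. Therefore
\[
R\pi_*C_\alpha\;\simeq\;\big[I_\beta\Omega_X^{n-k}\to I_{\beta+1}\Omega_X^{n-k+1}\to\cdots\to I_\alpha\Omega_X^n\big]
\]
with differential $df\wedge$, and $\HH^n(Y,C_\alpha)\cong I_\alpha/JI_{\alpha-1}$. By Theorem~\ref{thm:micro}, the $f_i$ form a regular sequence on the associated graded module. Thus $JI_{\alpha-1}=J\cap I_\alpha$, and the induced filtration on $\OO_X/J$ has its jumps at $\alpha_1,\dots,\alpha_\mu$. The claim follows.
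\end{proof}

\subsection{Reduction modulo \texorpdfstring{$p$}{p}}\label{sec:modp}
Only finitely many distinct complexes $C_\alpha$ have $\alpha<n$. Spread out all the data over a finitely generated $\mathbb{Z}$-algebra. By generic freeness, for every large prime $p$ there is a fiber over a finite field $\F$ of characteristic $p$ with the following properties:
\begin{itemize}
\item $\pi$ is a log resolution, $R\pi_*\omega_Y=\omega_X$, and $df/f$ vanishes nowhere;
\item $J$ has colength $\mu$ at the origin;
\item Proposition~\ref{prop:resolution} holds, and the modules of finite length in it are supported at the origin.
\end{itemize}
We base change this fiber to $R=\F[[x_1,\dots,x_n]]$, with maximal ideal $\m$, and keep the same notation. The ring $R$ is free over $R^p$ on the monomials $x^a$ with $0\le a_i<p$, so the de Rham differential extends to the base change.

We use two standard facts. First, the inverse Cartier operator, given by $h\mapsto h^p$ and $dh\mapsto h^{p-1}dh$, induces $p$-linear isomorphisms
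\begin{equation}\label{eq:cartier}
\Omega^i_R\;\cong\;\mathcal{H}^i(\Omega_R^\bullet,d),\qquad
\Omega^i_{b/p}\;\cong\;\mathcal{H}^i(\Omega^\bullet_b,d)\quad(b\in\mathbb{Z}).
\end{equation}
See \cite[Theorem 7.2]{Katz} and \cite[Section 3]{Hara}. The twist comes from the identity $\lceil(bN+1)/p\rceil=\lfloor bN/p\rfloor+1$, applied to the multiplicities $N$ of $D$. We denote the Cartier operator on $n$-forms by $\mathrm{C}$.

Second, let $Q$ be an $R$-module of finite length with an integrable connection $\nabla_1,\dots,\nabla_n$ such that $\nabla_i^p=0$ for all $i$. Cartier descent \cite[Theorem 5.1]{Katz} gives $Q=\bigoplus_{0\le a_i<p}x^aQ^\nabla$, and hence
\begin{equation}\label{eq:descent}
\dim Q\;=\;p^n\dim\Big(Q\Big/\sum_i\nabla_iQ\Big).
\end{equation}
Finally, we write $\Exp(u)=\sum_{j<p}u^j/j!$.

\section{Moment inequalities for spectral numbers}\label{sec:moment}

\begin{theorem}\label{thm:convex}
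For every convex function $\varphi\colon\mathbb{R}\to\mathbb{R}$ we have $\E[\varphi(\X_f)]\le\E[\varphi(\U_n)]$, and no smaller bound holds for all $f$.
\end{theorem}

We deduce the theorem from a statement in characteristic $p$. Work in the setting of Section~\ref{sec:modp} and fix an integer $A\ge1$. The operators $\nabla_i=\partial_i+\tau f_i$ on $R[\tau]$ commute. Put
\[
P\;:=\;R[\tau]\Big/\Big(\tau^AR[\tau]+\sum_i\nabla_iR[\tau]\Big),
\]
and let $\overline R\subseteq P$ be the image of $R$.

\begin{proposition}\label{prop:twobounds}
We have
\[
\sum_{t=0}^{A-1}\sigma(t/p)\;\le\;\dim_\F P/\overline R\;\le\;\frac{\mu}{p^n}\sum_{\gamma\in\{0,\dots,p-1\}^n}\big(A-1-|\gamma|\big)_+.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
Fix $s>0$ and take $A=\lceil sp\rceil$ in Proposition~\ref{prop:twobounds}. After division by $\mu p$, both outer terms are Riemann sums. Letting $p\to\infty$ gives
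\begin{equation}\label{eq:stoploss}
\E\big[(s-\X_f)_+\big]\;=\;\frac1\mu\int_0^s\sigma(\alpha)\,d\alpha\;\le\;\E\big[(s-\U_n)_+\big].
\end{equation}
On $[0,n]$, the function $\varphi$ is the sum of an affine function and an integral of the functions $u\mapsto(s-u)_+$ against a positive measure. Both variables have mean $n/2$, so the inequality follows.

For $f=x_1^d+\dots+x_n^d$, the variable $\X_f$ is a sum of $n$ independent variables uniform on $\{1/d,\dots,(d-1)/d\}$. It converges to $\U_n$ as $d\to\infty$, which proves optimality.
\end{proof}

\begin{corollary}\label{cor:moments}
For every integer $k\ge1$,
\[
\E\Big[\big(\X_f-\tfrac n2\big)^{2k}\Big]\;\le\;(2k)!\,[z^{2k}]\Big(\frac{\sinh(z/2)}{z/2}\Big)^n\;\le\;\Big(\frac n{12}\Big)^k(2k-1)!!.
\]
\end{corollary}

\begin{proof}
The middle term is the corresponding central moment of $\U_n$. As in \cite[Section 3.3]{CL}, the series $\sinh(z/2)/(z/2)$ is bounded coefficientwise by $e^{z^2/24}$, which gives the second inequality.
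\end{proof}

\begin{corollary}\label{cor:limit}
For every $s\in\mathbb{R}$,
\[
\big|\Pr(\X_f\le s)-\Pr(\U_n\le s)\big|^3\;\le\;3\Big(\frac n{12}-\Var\X_f\Big).
\]
Hence, for germs $g_j$ in $n$ variables, $\X_{g_j}$ converges to $\U_n$ in distribution if and only if $\Var\X_{g_j}\to n/12$.
\end{corollary}

\begin{proof}
By \eqref{eq:stoploss}, the function $\Delta(s)=\E[(s-\U_n)_+]-\E[(s-\X_f)_+]$ is nonnegative. Its integral is $\frac12(n/12-\Var\X_f)$, and its right derivative is $\Delta'(s)=\Pr(\U_n\le s)-\Pr(\X_f\le s)$. The density of $\U_n$ is at most $1$, so $\Delta'(s)-s$ is nonincreasing.

If $\Delta'(s)=\varepsilon>0$, it follows that $\Delta(s-\varepsilon+y)\ge y^2/2$ for $0\le y\le\varepsilon$. If $\Delta'(s)=-\varepsilon$, the same bound holds for $\Delta(s+\varepsilon-y)$. In both cases $\int\Delta\ge\varepsilon^3/6$, as required. Convergence in distribution implies convergence of the variances because all the variables take values in $[0,n]$.
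\end{proof}

It remains to prove Proposition~\ref{prop:twobounds}.

\subsection{The upper bound}
Since $\partial_i^p=0$ on $R$, Jacobson's formula $(\partial_i+h)^p=\partial_i^p+h^p+\partial_i^{p-1}(h)$ gives
\begin{equation}\label{eq:pcurv}
(\partial_i\pm\tau f_i)^p\;=\;\pm\tau^pf_i^p.
\end{equation}
Consider the $R$-module
\[
Q\;:=\;R[\tau]\Big/\Big(\tau^AR[\tau]+\tau^pJ^{[p]}R[\tau]+\sum_{\gamma\in\mathbb{Z}_{\ge0}^n}\nabla^\gamma R\Big).
\]
The operators $\nabla_i$ act on $Q$. By \eqref{eq:pcurv}, they satisfy $\nabla_i^p=0$ there, and $Q/\sum_i\nabla_iQ=P/\overline R$. For $h\in R$,
\begin{equation}\label{eq:symbol}
\nabla^\gamma h\;=\;\tau^{|\gamma|}f_1^{\gamma_1}\cdots f_n^{\gamma_n}h\;+\;(\text{terms of lower degree in }\tau).
\end{equation}
Filter $Q$ by the degree in $\tau$. By \eqref{eq:symbol}, the $k$-th graded piece is a quotient of $R/(J^k+J^{[p]})$. For $k<p$ this uses the inclusion $J^{[p]}\subseteq J^k$. Since $R$ is free of rank $\mu$ over $\F[[f_1,\dots,f_n]]$,
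\[
\dim R/(J^k+J^{[p]})\;=\;\mu\cdot\#\big\{\gamma\in\{0,\dots,p-1\}^n:|\gamma|<k\big\}.
\]
Summing over $k<A$ and applying \eqref{eq:descent} proves the upper bound.

\subsection{A filtration on twisted de Rham complexes}\label{sec:dec}
We use two complexes of sheaves, the first on $Y$ and the second on $\operatorname{Spec}R$. In both of them $\tau^A=0$:
\[
K\;:=\;\Big(\bigoplus_{0\le b<A}\tau^b\,\Omega_b^\bullet,\;d+\tau\,df\wedge\Big),\qquad
M\;:=\;\Big(\bigoplus_{0\le b<A}\tau^b\,\Omega_R^\bullet,\;d-\tau\,df\wedge\Big).
\]
Let $L=\bigoplus_b\tau^bL_b$ be either one, with differential $\nabla=d\pm\tau\,df\wedge$, and put $L_b=0$ unless $0\le b<A$. Write $L_{\ge b}=\bigoplus_{c\ge b}\tau^cL_c$. For $t\in\mathbb{Z}$, define a subcomplex $G^tL$ by
\[
(G^tL)^i\;:=\;\big\{\omega\in L^i_{\ge t+pi}\;:\;\nabla\omega\in L^{i+1}_{\ge t+p(i+1)}\big\}.
\]

\begin{lemma}\label{lem:dec}
Taking the coefficient of $\tau^{t+pi}$ in degree $i$ induces a quasi-isomorphism from $G^tL/G^{t+1}L$ to the complex with terms $\mathcal{H}^i(L_{t+pi},d)$ and differential $\mp f^{p-1}df\wedge$.
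\end{lemma}

\begin{proof}
Multiplication by $e=\Exp(\mp\tau f)$ is an automorphism of each $L^i$. It preserves $L_{\ge b}$ and is the identity on $L_{\ge b}/L_{\ge b+1}$. Since $(p-1)!=-1$ in $\F$,
\[
e^{-1}\nabla e\;=\;d\mp\tau^pe^{-1}f^{p-1}df\wedge,
\]
and we may compute with this differential.

Let $Z^i_c\subseteq L^i_c$ be the sheaf of closed forms and put $b=t+pi$. Then
\[
(G^tL)^i=\bigoplus_{b\le c<b+p}\tau^cZ_c^i\;\oplus\;L^i_{\ge b+p},\qquad
(G^tL/G^{t+1}L)^i=Z^i_b\oplus\big(L^i_{b+p}/Z^i_{b+p}\big).
\]
The differential of a pair $(z,y)$ has first component $dy\mp f^{p-1}df\wedge z$. Hence $(z,y)\mapsto[z]$ is a surjective map of complexes. Take a cocycle $(z,y)$ in its kernel. Locally $z=dy'$, and after subtracting the differential of $(0,y')$ we may assume $z=0$. Then $dy=0$, so the cocycle vanishes. The kernel is therefore acyclic.
\end{proof}

Put $K^{(t)}:=G^{t-pn}K$, so that $K^{(0)}=K$. Lemma~\ref{lem:dec} and \eqref{eq:cartier} give
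\begin{align}
K^{(t)}/K^{(t+1)}&\;\simeq\;C_{t/p}&&(0\le t<A),\label{eq:grK}\\
G^tM/G^{t+1}M&\;\simeq\;(\Omega_R^\bullet,df\wedge)&&(0\le t<A-pn).\label{eq:grM}
\end{align}

Let $\mathsf H=H^n_\m(R)$. It has as a basis the monomials in which all exponents are negative, and its Frobenius map $\xi\mapsto\xi^p$ is injective. The local cohomology of a free $R$-module is concentrated in degree $n$, so
\[
W\;:=\;\HH^n_\m(M)\;=\;\big\{\eta\in\mathsf H[\tau]/\tau^A\;:\;(\partial_i-\tau f_i)\eta=0\text{ for all }i\big\}.
\]
Let $W_t=W\cap\tau^t\mathsf H[\tau]$.

\begin{lemma}\label{lem:W}
Let $0\le t<A$. The coefficient of $\tau^t$ identifies $W_t/W_{t+1}$ with
\[
\{\xi^p:\xi\in\mathsf H,\ J\xi=0\}\quad\text{if }t<A-p,\qquad
\{\xi^p:\xi\in\mathsf H\}\quad\text{if }t\ge A-p.
\]
The first space has dimension $\mu$. Every element of $W_t$ lies in the image of $\HH^n_\m(G^tM)$.
\end{lemma}

\begin{proof}
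The coefficient of $\tau^t$ in $\eta\in W_t$ is killed by all the $\partial_i$, so it has the form $\xi^p$. If $t<A-p$, then \eqref{eq:pcurv} gives $(f_i\xi)^p=0$, and hence $J\xi=0$. By Matlis duality, such $\xi$ form a space of dimension $\mu$. By descending induction on $t$, it now suffices to realize each admissible $\xi^p$ by a class in $\HH^n_\m(G^tM)$.

If $t\ge A-p$, the sheaf $\tau^t\Exp(\tau f)\OO^p$ is killed by the differential. It is therefore a subcomplex of $G^tM$ concentrated in degree $0$, and it yields the class $\tau^t\Exp(\tau f)\xi^p$.

Suppose $t<A-p$ and $J\xi=0$. Define $M'$ like $M$, with $A+pn$ in place of $A$. By \eqref{eq:grM}, every graded piece of $G^tM'/G^AM'$ is quasi-isomorphic to the Koszul complex $(\Omega_R^\bullet,df\wedge)\simeq R/J[-n]$. For this complex, $\HH^n_\m$ is the annihilator of $J$ in $\mathsf H$, and $\HH^{n+1}_\m=0$. Thus $\xi$ lifts to $\HH^n_\m(G^tM'/G^AM')$. Reduction modulo $\tau^A$ kills $G^AM'$ and sends $G^tM'$ into $G^tM$. The image of the lift is the required class.
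\end{proof}

\subsection{The lower bound}
We construct a map $\HH^n(Y,K)\to P$ whose image contains $\overline R$, and we estimate its cokernel.

\medskip\noindent\textbf{Step 1. The trace map.}
Let $\Res\colon H^n_\m(\Omega^n_R)\to\F$ take the coefficient of $dx/(x_1\cdots x_n)$. It kills exact forms and satisfies $\Res\omega=(\Res\mathrm{C}\omega)^p$. The pairing $[\tau^{A-1}]\Res(u\eta\,dx)$ identifies $R[\tau]/\tau^A$ with the full linear dual of $\mathsf H[\tau]/\tau^A$. Under it, $\nabla_i$ is the transpose of $-(\partial_i-\tau f_i)$. Hence $P=W^*$.

Let $Y_0=\pi^{-1}(0)$. The fibers of $\pi$ have dimension less than $n$, so $H^n(Y,\Omega_Y^i)=0$. Also $H^{n-1}(Y,\omega_Y)=0$. It follows that the pullback
\[
H^n_\m(\Omega_R^i)\;=\;H^{n-1}(Y\setminus Y_0,\Omega^i_Y)\;\longrightarrow\;H^n_{Y_0}(Y,\Omega_Y^i)
\]
is surjective for all $i$ and bijective for $i=n$. Since $Y$ is Noetherian of dimension $n$, the functors $H^j_{Y_0}$ vanish on all abelian sheaves for $j>n$. Therefore $\Res$ descends to
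\[
\HH^{2n}_{Y_0}(Y,\Omega_Y^\bullet)\;=\;H^n_{Y_0}(Y,\omega_Y)\big/dH^n_{Y_0}(Y,\Omega_Y^{n-1}).
\]
The wedge product is a map of complexes $K\otimes_\F\pi^{-1}M\to(\Omega_Y^\bullet[\tau]/\tau^A,d)$. Define
\[
\Tr\colon\HH^n(Y,K)\longrightarrow W^*=P,\qquad \Tr(\kappa)(\eta)\;=\;[\tau^{A-1}]\Res(\kappa\cup\pi^*\eta).
\]
With the appropriate sign convention for the cup product, $\Tr$ sends $h\,dx\in H^0(Y,\Omega^n_0)$ to the class of $h$. So its image contains $\overline R$.

\medskip\noindent\textbf{Step 2. The trace respects the filtrations.}
For $0\le t\le A$, let $P^t\subseteq P$ be the annihilator of $W_{A-t}$. Thus $P^0=P$ and $P^A=0$. Let $T^t\subseteq P$ be the image of $\HH^n(Y,K^{(t)})$ under $\Tr$. We claim that $T^t\subseteq P^t$.

By Lemma~\ref{lem:W}, any $\eta\in W_{A-t}$ comes from $G^{A-t}M$. The product of an $i$-form in $K^{(t)}$ with an $(n-i)$-form in $G^{A-t}M$ has order in $\tau$ at least
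\[
(t-pn+pi)+\big(A-t+p(n-i)\big)\;=\;A,
\]
so it vanishes. The wedge product of these two subcomplexes therefore factors through a complex concentrated in degrees less than $n$. Such a complex has $\HH^{2n}_{Y_0}=0$, which proves the claim.

\medskip\noindent\textbf{Step 3. The range $t<p$.}
Let $t<\min(p,A)$. By Lemma~\ref{lem:W}, $W_{A-1-t}/W_{A-t}$ consists of the classes $\eta_\xi=\tau^{A-1-t}\Exp(\tau f)\xi^p$ with $\xi\in\mathsf H$. We identify its dual $P^t/P^{t+1}$ with $R$, $p$-linearly, by letting $h\in R$ act as $\eta_\xi\mapsto\Res(h\xi\,dx)^p$.

For a function $g$ and an $n$-form $\omega=\tau^t\omega_t+\cdots$ in $K^{(t)}$, we have
\[
\mathrm{C}\Big([\tau^{A-1}]\big(\omega\cdot\tau^{A-1-t}\Exp(\tau f)g^p\big)\Big)\;=\;g\,\mathrm{C}(\omega_t).
\]
The residue factors through the map of complexes $\mathrm{C}\colon\Omega^\bullet_Y\to\omega_Y[-n]$. Hence the map $\HH^n(Y,K^{(t)})\to P^t/P^{t+1}$ induced by $\Tr$ is the composite
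\[
\HH^n(Y,K^{(t)})\;\longrightarrow\;\HH^n(Y,C_{t/p})\;\cong\;I_{t/p}\;\subseteq\;R
\]
given by \eqref{eq:grK}. Its kernel is the image of $\HH^n(Y,K^{(t+1)})$, so $T^t\cap P^{t+1}=T^{t+1}$. Its cokernel has dimension at least $\sigma(t/p)$. Put $B=\min(p,A)$. Induction on $t$ gives
\begin{equation}\label{eq:low}
T^0\cap P^B=T^B,\qquad \dim P/(T^0+P^B)\;\ge\;\sum_{t<B}\sigma(t/p).
\end{equation}
Since $\overline R\subseteq T^0$, this proves the lower bound when $A\le p$.

\medskip\noindent\textbf{Step 4. The range $t\ge p$.}
Assume $A>p$. Lemma~\ref{lem:W} gives $\dim P^p=\dim W/W_{A-p}=\mu(A-p)$. For $p\le t<A$, \eqref{eq:grK} and Proposition~\ref{prop:resolution} give $\dim T^t/T^{t+1}\le\mu-\sigma(t/p)$. By Step~2 we have $T^A=0$. Therefore
\[
\dim P^p/T^p\;\ge\;\sum_{p\le t<A}\sigma(t/p).
\]
Together with \eqref{eq:low}, this yields $\dim P/T^0\ge\sum_{t<A}\sigma(t/p)$. This completes the proof of Proposition~\ref{prop:twobounds}.\qed

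\section{The spectral genus}\label{sec:genus}

\begin{theorem}\label{thm:genus}
Every isolated hypersurface singularity in $n\ge2$ variables satisfies
\[
\pg\;\le\;\frac{\mu-1}{(n+1)!}.
\]
\end{theorem}

The gain over Theorem~\ref{thm:convex} comes from comparing Frobenius powers with ordinary powers. After rescaling, the former are described by unions of unit cubes and the latter by convex regions.

\subsection{A bound by lattice cubes}
Let $m\ge2$ be the multiplicity of $f$ and put $q=m-1$. Choose linear coordinates in which $x_1^m$ occurs in $f$. The \emph{initial monomial} of a power series is the lexicographically largest of its monomials of lowest degree, with $x_1>\dots>x_n$. An $\m$-primary ideal has the same colength as its initial ideal.

Let $\mathfrak a=I_{1-\varepsilon}$ with $0<\varepsilon\ll1$. Its colength is $\ell:=\#\{i:\alpha_i<1\}$. Let $\Lambda$ be the union of the $\ell$ cubes $b+[0,1)^n$ for which $x^b\notin\ini(\mathfrak a)$.

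For $r\ge1$, let $\Gamma_r$ be the Newton polyhedron of $\ini(J^r)$, and define
\[
\nu_r(u)\;:=\;\sup\big\{s\ge0:u\in\tfrac sr\,\Gamma_r\big\}\qquad(u\in\mathbb{R}^n_{\ge0}).
\]
This function is continuous, concave, homogeneous of degree $1$, and positive away from $0$. Write $|u|=u_1+\dots+u_n$. Since $\ini(f_1)=x_1^q$ and $J\subseteq\m^q$,
\begin{equation}\label{eq:nu}
\nu_r(1,0,\dots,0)\;=\;\frac1q,\qquad \nu_r(u)\;\le\;\frac{|u|}q.
\end{equation}
Let $\mu_r$ be the multiplicity of $\ini(J^r)$ divided by $r^n$. The set $\{\nu_r<1\}$ has volume $\mu_r/n!$, so
\begin{equation}\label{eq:volume}
\int_{\mathbb{R}^n_{\ge0}}(1-\nu_r)_+\;=\;\frac{\mu_r}{(n+1)!}.
\end{equation}
The ideals $\ini(J^r)$ form a graded sequence. For such a sequence the normalized multiplicities and the normalized colengths have the same limit \cite{Mus}. Thus $\mu_r\to\mu$ as $r\to\infty$.

\begin{proposition}\label{prop:cubes}
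For every $r\ge1$ we have $\pg\le\int_\Lambda(1-\nu_r)$.
\end{proposition}

\begin{proof}
Reduce modulo a large prime $p$ as in Section~\ref{sec:modp}, in such a way that $\ini(\mathfrak a)$ and $\ini(J^r)$ are unchanged and $I_{(p-1)/p}=\mathfrak a$. We first note that
\begin{equation}\label{eq:test}
f^t\in I_{t/p}^{[p]}\qquad(0\le t<p).
\end{equation}
This is the familiar inclusion of test ideals in multiplier ideals. Indeed, write $f^t=\sum x^ag_a^p$ with $0\le a_i<p$. Then $g_a\,dx=\mathrm{C}\big(f^t\prod_ix_i^{p-1-a_i}\,dx\big)$. This form lies in $I_{t/p}\,dx$, because $\mathrm{C}$ maps $\Omega^n_t$ to $\Omega^n_{t/p}$ by \eqref{eq:cartier}.

Let $S=R/\mathfrak a^{[p]}$ and $N=\sum_\gamma\nabla^\gamma S\subseteq S[\tau]$. We estimate $\dim N$ from both sides.

By \eqref{eq:test}, $f^{p-1}=0$ in $S$. Hence $e=\Exp(\tau f)$ is a unit of $S[\tau]$ and satisfies $\partial_ie=\tau f_ie$. So $e\,\nabla^\gamma h=\partial^\gamma(eh)$ for $h\in S$. Frobenius powers of ideals are stable under derivations. By \eqref{eq:test}, it follows that $eN\subseteq\bigoplus_{t<p}\tau^t\,I_{t/p}^{[p]}/\mathfrak a^{[p]}$. Therefore
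\[
\dim N\;\le\;p^n\sum_{t<p}\big(\ell-\sigma(t/p)\big)\;=\;p^{n+1}(\ell-\pg)+O(p^n).
\]

On the other hand, \eqref{eq:symbol} gives $\dim N\ge\sum_{k\ge0}\dim J^kS$. Comparing colengths shows that $\ini(\mathfrak a^{[p]})=\ini(\mathfrak a)^{[p]}$. Hence $\dim J^kS$ is at least the number of lattice points $b\in p\Lambda$ with $x^b\in\ini(J^k)$.

Let $x^{b_1},\dots,x^{b_c}$ generate $\ini(J^r)$. Every lattice point $b$ dominates, coordinatewise, a combination $\sum\lambda_jb_j$ with $\lambda_j\ge0$ and $\sum\lambda_j=\nu_r(b)/r$. Rounding down the $\lambda_j$ shows that $x^b\in\ini(J^k)$ for all $k\le\nu_r(b)-rc$. Thus
\[
\dim N\;\ge\;\sum_{b\in p\Lambda\cap\mathbb{Z}^n}\big(\nu_r(b)-rc\big)\;=\;p^{n+1}\int_\Lambda\nu_r+O(p^n).
\]
Letting $p\to\infty$ gives $\int_\Lambda\nu_r\le\ell-\pg$. Since $\Lambda$ has volume $\ell$, this is the assertion.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:genus}}
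We distinguish two cases.

\medskip\noindent\textbf{Case (1). $n\ge3$.}
By \eqref{eq:nu}, Lemma~\ref{lem:gap} in Appendix~\ref{sec:app} applies to $\nu_r$ and $\Lambda$. Combined with Proposition~\ref{prop:cubes} and \eqref{eq:volume}, it gives $\pg\le(\mu_r-1)/(n+1)!$. Now let $r\to\infty$.

\medskip\noindent\textbf{Case (2). $n=2$.}
Here we use the second moment. Let $\psi(u)=6u^2-6u+1$ and $\Psi=\sum_i\psi(\{\alpha_i\})$, where the braces denote the fractional part. Since $\psi(u)=\psi(1-u)$, we have $\psi(\{\alpha_i\})=\psi(|\alpha_i-1|)$. Also $\sum_i|\alpha_i-1|=2\pg$. Therefore
\[
12\,\pg\;=\;6\mu\Var\X_f+\mu-\Psi.
\]
Br\'elivet's theorem \cite[Corollary 7.8]{Bre} states that $\Var\X_f\le(\alpha_\mu-\alpha_1)/12=(1-\alpha_1)/6$. Moreover, $\alpha_1$ is the log canonical threshold of $f$, so $\alpha_1\ge1/m$.

Resolve $f$ by point blow-ups, starting at the origin. Let $E_j$ be the exceptional curves and $N_j$ their multiplicities in $D$. Let $E_j^\circ$ be the part of $E_j$ lying on no other component of $D$. By A'Campo's formula \cite{AC}, the monodromy has characteristic polynomial $(z-1)\prod_j(z^{N_j}-1)^{-\chi(E_j^\circ)}$. Since $\sum_{k=0}^{N-1}\psi(k/N)=1/N$,
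\[
\Psi\;=\;1-\sum_j\frac{\chi(E_j^\circ)}{N_j}\;\ge\;1-\sum_j\frac{\chi(E_j')}{N_j},
\]
where $E_j'$ is the part of $E_j$ lying on no other exceptional curve.

The last sum equals $2/m$ after the first blow-up. It is unchanged when we blow up the intersection of two exceptional curves. Blowing up a point of $E_j'$ changes it by $1/N-1/N_j$, where the new multiplicity $N$ is at least $N_j$. Hence $\Psi\ge1-2/m$, and
\[
12\,\pg\;\le\;2\mu-1-\frac{\mu-2}m.
\]
This proves the theorem when $\mu\ge m+2$. Since $\mu\ge(m-1)^2$, the remaining singularities are $A_1$, $A_2$, $A_3$ and $D_4$. Their spectral genera are $0,\frac16,\frac14,\frac13$, and the required bounds are $0,\frac16,\frac13,\frac12$.\qed

\appendix
\section{Supplement for Theorem~\ref{thm:genus}}\label{sec:app}

\begin{lemma}\label{lem:gap}
Let $n\ge3$ and $q\ge1$ be integers. Let $\nu$ be a continuous concave function on $\mathbb{R}^n_{\ge0}$ that is homogeneous of degree $1$, is positive away from $0$, and satisfies \eqref{eq:nu}. For every union $\Lambda$ of $\ell$ distinct cubes $b+[0,1)^n$ with $b\in\mathbb{Z}^n_{\ge0}$,
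\[
\delta\;:=\;\int_{\mathbb{R}^n_{\ge0}}(1-\nu)_+\;-\;\int_\Lambda(1-\nu)\;\ge\;\frac1{(n+1)!}.
\]
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{eq:delta}
\delta\;=\;\int_{\mathbb{R}^n_{\ge0}\setminus\Lambda}(1-\nu)_+\;+\;\int_\Lambda(\nu-1)_+.
\end{equation}
There are $\binom{q+n-1}{n}\ge\binom{q+2}3$ cubes with $|b|\le q-1$. On such a cube $1-\nu(b+u)\ge(1-|u|)/q$, so the integral of $(1-\nu)_+$ over it is at least $1/(q\,(n+1)!)$. We are done if at least $q$ of these cubes lie outside $\Lambda$. Otherwise
\begin{equation}\label{eq:ell}
\ell\;\ge\;\binom{q+2}3-q+1\;=\;\frac{3q^2}4+\frac{(q^2-4)(2q-3)}{12}\;\ge\;\frac{3q^2}4.
\end{equation}

For $0\le\theta<1$, let $\Sigma_\theta$ be the union of the slices $u_1\in\theta+\mathbb{Z}_{\ge0}$ of the orthant, with $(n-1)$-dimensional measure. The set $\Lambda\cap\Sigma_\theta$ has measure $\ell$. Let $w(\theta,s)$ be the measure of $\Sigma_\theta\cap\{\nu<s\}$. By \eqref{eq:delta} and Fubini's theorem,
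\begin{equation}\label{eq:layers}
\delta\;\ge\;\int_0^1\bigg(\int_0^1\big(w(\theta,s)-\ell\big)_+\,ds+\int_1^\infty\big(\ell-w(\theta,s)\big)_+\,ds\bigg)d\theta.
\end{equation}

Write $u=(u_1,u')$. The function $\nu$ is superadditive, so $\nu(u_1+\varepsilon,u')\ge\nu(u)+\varepsilon/q$ for $\varepsilon\ge0$. In particular, $\nu(u_1,\lambda u')\le\lambda\nu(u)$ for $\lambda\ge1$. Since $n-1\ge2$, these inequalities give
\begin{equation}\label{eq:mono}
w(\theta+\varepsilon,s+\varepsilon/q)\le w(\theta,s),\qquad w(\theta,\lambda s)\ge\lambda^2w(\theta,s),
\end{equation}
whenever $\theta\le\theta+\varepsilon<1$ and $\lambda\ge1$.

The function $w(\theta,1)$ is nonincreasing in $\theta$. Choose $a\in[0,1]$ such that it is at least $\ell$ for $\theta<a$ and at most $\ell$ for $\theta>a$. We use \eqref{eq:mono} to compare $\theta$ with values between $\theta$ and $a$ that tend to $a$. Put $h=|\theta-a|/q$. For $0<y<h$ we obtain
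\begin{align*}
w(\theta,1-h+y)&\;\ge\;\ell(1+y)^2&&\text{if }\theta<a,\\
w(\theta,1+h-y)&\;\le\;\ell(1-y)^2&&\text{if }\theta>a.
\end{align*}
The sum of the two inner integrals in \eqref{eq:layers} is therefore at least $\ell h^2$ for $\theta<a$, and at least $\ell(h^2-h^3/3)$ for $\theta>a$. Integrating over $\theta$ gives
\[
\delta\;\ge\;\ell\Big(\frac{a^3+(1-a)^3}{3q^2}-\frac{(1-a)^4}{12q^3}\Big)\;\ge\;\frac{\ell\big(a^3+(1-a)^3\big)}{4q^2}\;\ge\;\frac{\ell}{16q^2}.
\]
By \eqref{eq:ell}, $\delta\ge\frac3{64}>\frac1{24}\ge\frac1{(n+1)!}$.
\end{proof}

\end{document}
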